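\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\vep}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Unconditional and random unconditional structure of UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B09, 46B15, 46B03}
\keywords{Unconditional basis, random unconditional convergence, UMD space.}

\begin{abstract}
We show that every normalized weakly null sequence in a UMD space has an unconditional subsequence, and that every separable UMD space embeds into a space with an unconditional basis. Such a space also embeds into a UMD space with a basis of random unconditional convergence (RUC). The method embeds every separable superreflexive space into a superreflexive space with a basis. In the opposite direction, we solve a problem of Lopez-Abad and Tradacete by constructing a hereditarily indecomposable space with a basis all of whose block sequences are RUC.
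\end{abstract}
\maketitle

\section{Introduction}

A basic sequence $(x_n)$ in a Banach space is of \emph{random unconditional convergence} (RUC) with constant $C$ if, for all finitely supported scalars,
$$
\E\Big\|\sum_n\vep_na_nx_n\Big\|\le C\Big\|\sum_na_nx_n\Big\|,
$$
where $(\vep_n)$ are independent random signs. It is of \emph{random unconditional divergence} (RUD) with constant $C$ if $\|\sum_n a_nx_n\|\le C\,\E\|\sum_n\vep_na_nx_n\|$. The first notion is due to P. Billard, S. Kwapie\'n, A. Pe\l czy\'nski and Ch. Samuel \cite{BKPS}, and the second to J. Lopez-Abad and P. Tradacete \cite{LAT}. Together they amount to unconditionality.

The same three conditions can be imposed on martingales. A Banach space $X$ is a \emph{UMD space} if there is a constant $\beta$ such that
$$
\E\Big\|\sum_k\theta_kd_k\Big\|^2\le\beta^2\,\E\Big\|\sum_kd_k\Big\|^2
$$
for every finite $X$-valued martingale difference sequence $(d_k)$ and all signs $\theta_k$. The least such constant is denoted by $\beta(X)$. Following D. J. H. Garling \cite{Ga}, $X$ is UMD$^+$ if this inequality holds after averaging over the signs, and UMD$^-$ if the averaged inequality holds with the two sums interchanged. UMD spaces are the standard setting of vector-valued harmonic and stochastic analysis \cite{HNVW}. Our purpose is to see what unconditionality of martingales implies about sequences in the space itself.

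Martingales are a familiar source of unconditional sequences. A weakly null sequence in $L_p$, $1<p<\infty$, has a subsequence close to a block sequence of the Haar system, and the same argument is used in \cite[Section 5]{LAT} to find RUD subsequences in rearrangement invariant spaces. This reasoning needs a filtration acting on the space, with conditional expectations of finite rank. An abstract UMD space has nothing of the kind, and may even fail the approximation property. Its superreflexivity does not help either: after W. T. Gowers and B. Maurey \cite{GM} found a space without unconditional basic sequences, V. Ferenczi \cite{F1} found a uniformly convex one. To our knowledge, it was not known whether an infinite dimensional UMD space must contain any unconditional basic sequence.

We will show that no filtration is needed. Every normalized weakly null sequence in a UMD space has an unconditional subsequence, and in a UMD$^+$ (respectively, UMD$^-$) space it has a subsequence all of whose block sequences are RUC (respectively, RUD). This is Theorem \ref{subseq}. The tool is the extremal function of D. L. Burkholder \cite{Bu}. Since it is concave in the directions of the martingale increments, it can hardly increase when the increment is weakly small. It also follows that a UMD space of density $\kappa$ contains an unconditional family of cardinality $\kappa$ (Corollary \ref{density}).

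Our main result concerns the whole space: \emph{every separable UMD space is a subspace and a quotient of a UMD space with an unconditional finite dimensional decomposition, and therefore embeds into a space with an unconditional basis} (Theorem \ref{main}). The larger UMD space can be given a RUC basis, or a RUD basis. This is optimal, because the Schatten classes show that it cannot always be given an unconditional one. Combined with an argument of D. J. Aldous \cite{Al}, the theorem characterizes the separable UMD spaces as those $X$ for which $L_2(X)$ embeds into a space with an unconditional basis (Corollary \ref{char}). The closest earlier result is due to W. B. Johnson and B. Zheng \cite{JZh}: a separable reflexive space embeds into a space with an unconditional basis if every normalized weakly null tree in it has an unconditional branch. That theorem does not provide a UMD superspace, and we will not use it.

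The construction has an application outside the UMD class. M. Zippin \cite{Zi} embedded every separable reflexive space into a reflexive space with a basis. For superreflexive spaces, E. Odell and Th. Schlumprecht \cite{OS} obtained a reflexive superspace with a decomposition satisfying upper and lower $\ell_p$-type estimates. We will see that the superspace can be taken superreflexive and with a basis (Theorem \ref{super}).

Theorem \ref{subseq} leads back to Problem 1 of \cite{LAT}. If all block sequences of a basis are RUC, or if all are RUD, must the basis be unconditional, or at least have an unconditional block sequence? The Haar basis of $L_1$ is shown there to be a conditional basis with only RUD blocks, but it has unconditional blocks. We answer the problem negatively in both cases, even when the constants are arbitrarily close to $1$ (Theorem \ref{HI}).

All spaces are real, and f.d.d.\ stands for finite dimensional decomposition. Our terminology is that of \cite{LT}. We use freely that UMD spaces are reflexive and have type $p>1$, and that both UMD and superreflexivity pass to subspaces, duals, finite direct sums and to $L_q(\mu;X)$ for $1<q<\infty$ (see \cite{HNVW,Pi2}).

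\section{Weakly null sequences in UMD spaces}

\begin{theorem}\label{subseq}
Let $(x_n)$ be a normalized weakly null sequence in a Banach space $X$.
\begin{enumerate}
\item If $X$ is UMD, then $(x_n)$ has a $C$-unconditional subsequence for every $C>\beta(X)$.
\item If $X$ is UMD$^+$ (respectively, UMD$^-$), then $(x_n)$ has a basic subsequence all of whose block sequences are RUC (respectively, RUD), with a common constant.
\end{enumerate}
\end{theorem}

We treat the three cases together. In this section martingale difference sequences are finite, are defined on finite probability spaces, and begin with a term of mean zero. Let $L_2(X)$ be the Bochner space over $\{-1,1\}^\N$, and identify $X$ with the constant functions. Define $J_k=(S_k,T_k):X\to L_2(X)\oplus L_2(X)$ by
$$
J_kx=(x,(-1)^kx),\qquad J_kx=(x,\vep_kx),\qquad\text{or}\qquad J_kx=(\vep_kx,x),
$$
according to whether $X$ is assumed to be UMD, UMD$^+$ or UMD$^-$. In each case there is $\beta$, equal to $\beta(X)$ in the first one, such that every martingale difference sequence satisfies
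\begin{equation}\label{mart}
\E\Big\|\sum_kT_kd_k\Big\|^2\le\beta^2\,\E\Big\|\sum_kS_kd_k\Big\|^2.
\end{equation}
Fix $\gamma>\beta$. For $b=(u,v)\in L_2(X)\oplus L_2(X)$ put $\varphi(b)=\|v\|^2-\gamma^2\|u\|^2$ and
$$
U_k(b)=\sup\ \E\,\varphi\Big(b+\sum_{l\ge k}J_ld_l\Big),
$$
where the supremum runs over all $X$-valued martingale difference sequences $(d_l)_{l\ge k}$. The next lemma is a variant of Burkholder's construction \cite{Bu}.

\begin{lemma}\label{bellman}
\begin{enumerate}
\item[(a)] $\varphi\le U_{k+1}\le U_k$ and $U_k(0)=0$.
\item[(b)] $U_k$ is finite, and Lipschitz on bounded sets.
\item[(c)] For every $b$ and $k$ there is $x^*_{b,k}\in X^*$, with $x^*_{0,k}=0$, such that
$$
U_k(b+J_kz)\le U_k(b)+x^*_{b,k}(z)\qquad\text{for all }z\in X.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) follows from \eqref{mart}, since differences are allowed to vanish.

(b): Suppose that $\|u\|,\|v\|\le R$, and let $t^2=\E\|\sum_lS_ld_l\|^2$. For $t\ge R$, \eqref{mart} gives
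$$
\E\,\varphi\Big(b+\sum_lJ_ld_l\Big)\le(R+\beta t)^2-\gamma^2(t-R)^2.
$$
This is less than $-\gamma^2R^2\le\varphi(b)$ once $t$ exceeds some $t_0(R)$. So, on the set under consideration, the supremum may be restricted to sequences with $t\le t_0(R)$. The corresponding functions of $b$ are uniformly bounded and uniformly Lipschitz there.

(c): We check that $z\mapsto U_k(b+J_kz)$ is concave. Let $z=(z'+z'')/2$, and let $(d'_l)_{l\ge k}$ and $(d''_l)_{l\ge k}$ be martingale difference sequences on $\Omega'$ and $\Omega''$. Give mass $1/2$ to each part of the disjoint union of $\Omega'$ and $\Omega''$. On $\Omega'$ put $d_k=z'-z+d'_k$ and $d_l=d'_l$ for $l>k$, and proceed likewise on $\Omega''$. Then $(d_l)_{l\ge k}$ is a martingale difference sequence. Taking suprema, we get
$$
2U_k(b+J_kz)\ge U_k(b+J_kz')+U_k(b+J_kz'').
$$
The function is continuous by (b), hence concave, and the Hahn--Banach theorem gives $x^*_{b,k}$. For $b=0$ the function is also even, so it attains its maximum at $z=0$.
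\end{proof}

\begin{proposition}\label{transfer}
Let $0<\eta<1$, and let $K_1\subset K_2\subset\cdots$ be norm compact subsets of $B_X$ containing $0$. There are convex symmetric weak neighbourhoods $W_n$ of $0$, with $W_0=X$, having the following property. Suppose that $0=n_0<n_1<\dots<n_r$ and $z_i\in K_{n_i}\cap W_{n_{i-1}}$ for $1\le i\le r$. Then
\begin{equation}\label{tr1}
\Big\|\sum_iT_{k_i}z_i\Big\|^2\le\gamma^2\Big\|\sum_iS_{k_i}z_i\Big\|^2+\eta
\end{equation}
whenever $k_1\le\dots\le k_r$ and $1\le k_i\le i$. In the UMD case, if moreover $\max_i\|z_i\|=1$, then
\begin{equation}\label{tr2}
\max_{\theta_i=\pm1}\Big\|\sum_i\theta_iz_i\Big\|\le\frac{\gamma}{\sqrt{1-\eta}}\Big\|\sum_iz_i\Big\|.
\end{equation}
\end{proposition}

\begin{proof}
For $n\ge1$ let $C_n$ be the compact set of all sums $\sum_{i=1}^nJ_{k_i}z_i$ with $z_i\in K_n$ and $k_i\le n$. Apply Lemma \ref{bellman}(c) at the points of a sufficiently fine finite net of $C_n$, and use Lemma \ref{bellman}(b). The finitely many functionals so obtained determine a neighbourhood $W_n$ such that
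$$
U_k(b+J_kz)\le U_k(b)+\eta2^{-n}\qquad(b\in C_n,\ k\le n+1,\ z\in W_n\cap B_X).
$$
Given $z_i$ and $k_i$ as in the statement, put $b_i=\sum_{h\le i}J_{k_h}z_h$. As $i\le n_i$, we have $b_i\in C_{n_i}$ and $k_{i+1}\le n_i+1$. Hence $U_{k_1}(b_1)\le0$ and
$$
U_{k_{i+1}}(b_{i+1})\le U_{k_{i+1}}(b_i)+\eta2^{-n_i}\le U_{k_i}(b_i)+\eta2^{-n_i}.
$$
It follows that $\varphi(b_r)\le U_{k_r}(b_r)\le\eta$, which is \eqref{tr1}.

Up to a common factor $\pm1$, every sequence of signs has the form $((-1)^{k_i})_i$ with $(k_i)$ as above. Thus the left side $M$ of \eqref{tr2} satisfies $M^2\le\gamma^2\|\sum_iz_i\|^2+\eta$. Since $M\ge\max_i\|z_i\|=1$, this gives \eqref{tr2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subseq}]
We may assume that $(x_n)$ is basic with constant at most $2$. Apply Proposition \ref{transfer} with $K_n=\{ax_m:|a|\le1,\ m\le n\}$, and choose $n_1<n_2<\cdots$ with $x_{n_i}\in W_{n_{i-1}}$. Given finitely many scalars with $\max_i|a_i|=1$, put $z_i=a_ix_{n_i}$. Then \eqref{tr2} proves (1).

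For (2), let $A_1<A_2<\cdots$ be nonempty intervals partitioning the set of indices, and put $k_i=k$ for $i\in A_k$. We have $\|\sum_i\pm z_i\|\ge1/4$ for all signs, so the vectors $y_k=\sum_{i\in A_k}z_i$ satisfy
$$
\Big\|\sum_kT_ky_k\Big\|^2\le(\gamma^2+16\eta)\Big\|\sum_kS_ky_k\Big\|^2
$$
by \eqref{tr1}. In view of the Khintchine--Kahane inequality, this is the RUC, respectively the RUD, inequality for an arbitrary block sequence of $(x_{n_i})$.
\end{proof}

\begin{corollary}\label{density}
An infinite dimensional UMD space $X$ of density $\kappa$ contains, for every $\gamma>\beta(X)$, a normalized $\gamma$-unconditional family of cardinality $\kappa$.
\end{corollary}

\begin{proof}
As $X$ is reflexive, the separable case follows from Theorem \ref{subseq}. Let $\kappa$ be uncountable, and suppose that $x_\xi$ has been chosen for $\xi<\alpha$, where $\alpha<\kappa$. Let $D$ be the rational span of these vectors. There are fewer than $\kappa$ functionals $x^*_{b,k}$ with $b\in D\times D$ and $k\in\N$, so their span is not dense in $X^*$. By reflexivity they all vanish at some unit vector $x_\alpha$.

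Now let $\alpha_1<\dots<\alpha_r$, let $a_i$ be rational, let $k_1\le\dots\le k_r$, and put $b_i=\sum_{h\le i}J_{k_h}(a_hx_{\alpha_h})$. Lemma \ref{bellman} gives $\varphi(b_r)\le U_{k_r}(b_r)\le\dots\le U_{k_1}(b_1)\le0$, as required.
\end{proof}

In Theorem \ref{subseq}(2) one cannot expect an unconditional subsequence in general. Indeed, $L_1$ is UMD$^-$ \cite{Ga}, and it contains a normalized weakly null sequence without unconditional subsequences \cite{JMS}.

\section{Embeddings into spaces with RUC and RUD bases}

\begin{theorem}\label{main}
Let $X$ be a separable UMD space. There are a UMD space with a RUC basis and a UMD space with a RUD basis, each of which has a subspace and a quotient isomorphic to $X$. Both bases can be blocked into $1$-unconditional f.d.d.'s. In particular, $X$ embeds into a space with an unconditional basis.
\end{theorem}

\begin{theorem}\label{super}
Every separable superreflexive space is isomorphic to a subspace, and to a quotient, of a superreflexive space with a basis.
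\end{theorem}

Both theorems are proved in two steps. We first write $X$ as a quotient of a space with an f.d.d., and then enlarge the f.d.d.\ so that it can be refined to a basis.

\subsection{Finite dimensional decompositions}

Let $X$ be separable, reflexive and infinite dimensional. Fix a biorthogonal system $(x_i,x_i^*)_{i\ge1}$ such that $(x_i)$ has dense span and $(x_i^*)$ separates points \cite[Section 1.f]{LT}. We write $X(a,b]$ for the linear span of $\{x_i:a<i\le b\}$, and similarly $X(a,\infty)$. By weak compactness of $B_X$,
\begin{equation}\label{tail}
\text{every weak neighbourhood of $0$ contains $B_X\cap X(m,\infty)$ for some $m$.}
\end{equation}
Let $g$ be an increasing function on the nonnegative integers, with $g(0)=0$ and $g(n)>n$ for $n\ge1$. We call $(z_i)_{i=1}^r$ \emph{$g$-skipped} if there are $0=n_0<n_1<\dots<n_r$ such that $z_i\in X(g(n_{i-1}),n_i]$. The following is a form of the blocking technique of W. B. Johnson and M. Zippin \cite{JZi,Jo}; see also \cite{OS,JZh}.

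\begin{lemma}\label{block}
There are integers $0=N_{-1}=N_0<N_1<\cdots$, with $g(N_i)\le N_{i+1}$, such that every $x\in B_X$ is within distance $1/2$ of the sum of a $g$-skipped sequence $(z_i)_{i=1}^r$ with $z_i\in F_i:=X(N_{i-2},N_i]$.
\end{lemma}

\begin{proof}
Let $P_n=\sum_{i\le n}x_i^*\otimes x_i$ and $D_n=P_{g(n)}-P_n$. We claim that, given $a\ge0$ and $\eta>0$, there is $b>a$ such that for every $x\in B_X$ one can find $n$ and $e$ with
$$
a<n,\qquad g(n)\le b,\qquad e\in X(a,b],\qquad\|e\|<\eta,\qquad D_n(x-e)=0.
$$
For $n>a$ and $e_0\in X(a,\infty)$ consider the weakly open set
$$
O(n,e_0)=\{x\in X:\|e_0\|+\|D_n(x-e_0)\|<\eta\}.
$$
These sets cover $X$. Indeed, $x-P_ax$ lies in the closure of $X(a,\infty)$, so there are $n>a$ and $u\in X(a,n]$ such that $w=x-P_ax-u$ has norm less than $\eta$. Since $D_n(x-w)=0$, we have $x\in O(n,e_0)$ for any $e_0\in X(a,\infty)$ close enough to $w$. Thus finitely many of these sets cover $B_X$. Take $b$ beyond the corresponding numbers $g(n)$ and the supports of the corresponding vectors $e_0$. For $x\in O(n,e_0)$, the vector $e=e_0+D_n(x-e_0)$ proves the claim.

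Let $N_i$ be the number given by the claim for $a=N_{i-1}$ and $\eta=2^{-i-2}$. Note that $g(N_{i-1})\le N_i$. Given $x\in B_X$, choose $r$ and $x'\in B_X\cap X(0,N_{r-1}]$ with $\|x-x'\|<1/4$. For $1\le i<r$ let $n_i$ and $e_i\in X(N_{i-1},N_i]$ be given by the claim for $x'$, and put $n_0=0$ and $n_r=N_r$. The vector $y=x'-\sum_{i<r}e_i$ satisfies $\|x-y\|<1/2$, and its coordinates vanish on each interval $(n_i,g(n_i)]$. It remains to let $z_i$ be the part of $y$ supported on $(g(n_{i-1}),n_i]$.
\end{proof}

\begin{proposition}\label{quot}
\begin{enumerate}
\item[(a)] Every separable UMD space $X$ is a quotient of a subspace of $L_2(X)$ with a $1$-unconditional f.d.d.
\item[(b)] Every separable superreflexive space $X$ is a quotient of a subspace of $X\oplus\ell_q(X)$ with an f.d.d., for some $2\le q<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $X$ is infinite dimensional.

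(a): Apply Proposition \ref{transfer} with $K_n=B_X\cap X(0,n]$. By \eqref{tail} we can choose $g$ with $B_X\cap X(g(n),\infty)\subset W_n$. By \eqref{tr2}, all $g$-skipped sequences are unconditional with a common constant $C$. Take $(F_i)$ from Lemma \ref{block}, and let $Z$ be the closure in $L_2(X)$ of the finite sums $\sum_i\vep_iz_i$ with $z_i\in F_i$. The spaces $\vep_iF_i$ form a $1$-unconditional f.d.d.\ of $Z$. Put
$$
Q\Big(\sum_i\vep_iz_i\Big)=\sum_iz_i.
$$
As $F_{i+3}\subset X(g(N_i),\infty)$, the terms whose indices lie in one residue class modulo $3$ form a $g$-skipped sequence. Arguing as for the skipping RUD sequences of \cite[Section 2]{LAT}, we get
$$
\Big\|\sum_iz_i\Big\|\le C\sum_{s=0}^2\Big\|\sum_{i\equiv s}\vep_iz_i\Big\|_{L_2(X)}\le3C\Big\|\sum_i\vep_iz_i\Big\|_{L_2(X)}.
$$
So $Q:Z\to X$ is bounded. For $x\in B_X$, Lemma \ref{block} provides $z=\sum_i\vep_iz_i$ with $\|x-Qz\|\le1/2$ and $\|z\|\le C\|\sum_iz_i\|\le3C/2$. By successive approximation, $Q$ is onto.

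(b): For each $n\geq1$ take finitely many norm one functionals which $\frac34$-norm $X(0,n]$. By \eqref{tail}, choose $g(n)$ so that they have norm at most $1/8$ on $X(g(n),\infty)$. Distinguishing whether $\|v\|\le2\|u\|$ or not, we obtain
\begin{equation}\label{two}
\|u\|\le2\|u+v\|\qquad\text{for }u\in X(0,n],\ v\in X(g(n),\infty).
\end{equation}
Hence the nonzero terms of a $g$-skipped sequence are basic with constant at most $2$. By a theorem of R. C. James \cite{Ja}, superreflexivity gives $C$ and $2\le q<\infty$ such that all basic sequences in $X$ with constant at most $2$ satisfy
\begin{equation}\label{james}
\Big(\sum_i\|z_i\|^q\Big)^{1/q}\le C\Big\|\sum_iz_i\Big\|.
\end{equation}
Take $(F_i)$ from Lemma \ref{block}, and let $Z$ be the completion of the finite sequences $(z_i)$, $z_i\in F_i$, under the norm
$$
\Big\|\sum_iz_i\Big\|+\Big(\sum_i\|z_i\|^q\Big)^{1/q}.
$$
By \eqref{two}, $\|\sum_{i\le t}z_i\|\le2(\|\sum_iz_i\|+\|z_{t+1}\|+\|z_{t+2}\|)$, so the coordinate spaces form an f.d.d.\ of $Z$. The map $(z_i)\mapsto\sum_iz_i$ is bounded, and it is onto $X$ as in (a), by Lemma \ref{block} and \eqref{james}.
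\end{proof}

\subsection{From decompositions to bases}

A. Pe\l czy\'nski \cite{Pe} refines an f.d.d.\ by writing the identity of each piece as a long sum of small rank one operators. His norm is a supremum of partial sums, and it does not preserve superreflexivity. We keep his decomposition but use a dyadic Besov norm.

\begin{proposition}\label{basis}
Every Banach space $Z$ with an f.d.d.\ is isomorphic to a complemented subspace of a space $Y\subset\ell_2(Z)$ with a basis. If the f.d.d.\ is $1$-unconditional and $Z$ has type $p>1$, then the basis can be taken RUC and with a $1$-unconditional blocking.
\end{proposition}

\begin{proof}
Let $(F_n)$ be the f.d.d., with coordinate projections $\pi_n$. Fix $1<w<2$; in the second case we take $p\le 2$ and require $w>2^{2/p-1}$. Let $\mc D_l$ be the family of dyadic subintervals of $[0,1)$ of length $2^{-l}$. For a dyadic step function $a:[0,1)\to Z$ write $a(I)=\int_Ia$, and put
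$$
b_l(a)=\Big(w^l\sum_{I\in\mc D_l}\|a(I)\|^2\Big)^{1/2},\qquad\tn a=\Big(\sum_{l\ge0}b_l(a)^2\Big)^{1/2}.
$$
This is finite because $b_l(a)\le(w/2)^{l/2}\|a\|_\infty$. The resulting normed space is isometric to a subspace of $\ell_2(Z)$, and operators on $Z$ act on it pointwise without increase of norm.

Choose an Auerbach basis of each $F_n$, and $r_n$ with $2^{r_n}\ge\dim F_n$. Choose $L_1<L_2<\cdots$ such that $L_n\ge r_n$ and
\begin{equation}\label{Ln}
(2^{r_n}+1)\sum_{l>L_n-r_n}(w/2)^{l/2}\le2^{-n}.
\end{equation}
Label each $I\in\mc D_{L_n}$ with an Auerbach vector $u_{n,I}$ of $F_n$, in such a way that all the labels occur inside every interval of $\mc D_{L_n-r_n}$. Let $G_n$ be the span of the functions $\chi_Iu_{n,I}$, $I\in\mc D_{L_n}$, and let $Y$ be the completion of $\sum_nG_n$.

\emph{The basis.} Order the functions $\chi_Iu_{n,I}$ first by $n$ and then from left to right. The partial sum projections have the form $a\mapsto(\pi_1+\dots+\pi_{n-1})a+\chi_{[0,t)}\pi_na$, with $t$ dyadic. At most one $I\in\mc D_l$ has $t$ in its interior, and then $I\cap[0,t)$ is a disjoint union of at most one interval from each $\mc D_m$, $m>l$. Therefore
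$$
b_l(\chi_{[0,t)}a)\le b_l(a)+\sum_{m>l}w^{-(m-l)/2}\,b_m(a).
$$
By Young's convolution inequality, the projections are uniformly bounded.

\emph{Complementation.} For $z\in F_n$ define $V_nz\in G_n$ as follows. Inside each interval of $\mc D_{L_n-r_n}$, and for each Auerbach vector $u$ with coordinate functional $u^*$, fix one subinterval labelled $u$. Let $V_nz=2^{r_n}u^*(z)u$ on it, and let $V_nz=0$ off the fixed subintervals. Then $\|V_nz\|_\infty\le2^{r_n}\|z\|$, and $V_nz$ has the same integral as the constant function $z$ over each interval of $\mc D_{L_n-r_n}$. By \eqref{Ln}, $\tn{V_nz-z}\le2^{-n}\|z\|$. Consequently $Vz=\sum_nV_n\pi_nz$ defines a bounded operator $V:Z\to Y$. The contraction $a\mapsto\int_0^1a$ is a left inverse of $V$.

\emph{The RUC inequality.} Suppose that $(F_n)$ is $1$-unconditional, so that $(G_n)$ is too. Let $T$ be the type $p$ constant of $Z$, computed with second moments, and let $\kappa^2=2^{2/p-1}/w<1$. Take a finite sum $a=\sum_na_n$ with $a_n\in G_n$, and let $a^\vep=\sum_na_n^\vep$ be obtained by putting random signs on its coefficients. Fix $l$ and $I\in\mc D_l$. If $L_n\le l$, then $a_n^\vep(I)=\pm a_n(I)$, whence $b_l(\sum_{L_n\le l}a_n^\vep)\le b_l(a)$. If $L_n>l$, then type $p$ and H\"older's inequality give
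$$
\E\|a_n^\vep(I)\|^2\le T^2\,2^{(L_n-l)(2/p-1)}\sum_{I'\in\mc D_{L_n},\,I'\subset I}\|a_n(I')\|^2,
$$
whence $(\E\,b_l(a_n^\vep)^2)^{1/2}\le T\kappa^{L_n-l}b_{L_n}(a)$. As the $L_n$ are distinct,
$$
(\E\,b_l(a^\vep)^2)^{1/2}\le b_l(a)+T\sum_{m>l}\kappa^{m-l}b_m(a).
$$
Young's inequality now yields $\E\tn{a^\vep}\le(1+T/(1-\kappa))\tn a$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{super}]
By Proposition \ref{quot}, $X$ and $X^*$ are quotients of spaces $Z_1$ and $Z_2$ with f.d.d.'s. These are superreflexive, and if $X$ is UMD they can be taken UMD with $1$-unconditional f.d.d.'s. The space $Z=Z_1\oplus_2Z_2^*$ has the same properties, and $X$ is isomorphic to a subspace and to a quotient of it. Proposition \ref{basis} applied to $Z$ gives Theorem \ref{super} and the RUC part of Theorem \ref{main}.

For the RUD part, apply Proposition \ref{basis} to $Z^*$ and dualize. The functionals biorthogonal to a RUC basis are RUD \cite[Section 2]{LAT}, and by reflexivity they form a basis. Finally, every space with an unconditional f.d.d.\ embeds into a space with an unconditional basis \cite[Theorem 1.g.5]{LT}.
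\end{proof}

\begin{corollary}\label{char}
A separable Banach space $X$ is UMD if and only if $L_2(X)$ embeds into a space with an unconditional basis.
\end{corollary}

\begin{proof}
If $X$ is UMD, so is $L_2(X)$, and Theorem \ref{main} applies. The converse goes back to \cite{Al}, and we recall the argument. It is enough to test UMD on differences $d_k=\vep_kv_k(\vep_1,\dots,\vep_{k-1})$ \cite[Section 4.2]{HNVW}. Replacing each $\vep_k$ by $\vep_{n_k}$, with $n_1<n_2<\cdots$, does not change their joint distribution. For fixed $n_1,\dots,n_{k-1}$, the new $k$-th difference tends weakly to $0$ as $n_k\to\infty$. So the differences can be placed arbitrarily close to successive blocks of the unconditional basis.
\end{proof}

\begin{remark}
(a) For $1<p<\infty$, $p\ne2$, the Schatten class $C^p$ is UMD but does not embed into any Banach lattice of finite cotype \cite{Pi1}. Hence, in Theorem \ref{main}, the basis of the UMD superspace cannot be required to be RUC and RUD at the same time.

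(b) The noncommutative spaces $L_p(\mc M)$, $1<p<\infty$, are UMD \cite{PX2}. So Theorem \ref{subseq} applies to them, and Theorem \ref{main} to their separable subspaces, whether or not $\mc M$ is hyperfinite.
\end{remark}

\section{RUC and RUD blocks without unconditional sequences}

A Banach space is \emph{hereditarily indecomposable} if none of its closed subspaces is the direct sum of two infinite dimensional closed subspaces. Such a space contains no unconditional basic sequence.

\begin{theorem}\label{HI}
For every $\delta>0$ there is a reflexive Banach space $X$ with a basis $(e_n)$ such that
\begin{enumerate}
\item every block sequence of $(e_n)$ is $(1+\delta)$-RUC;
\item every block sequence of $(e_n^*)$ is $(1+\delta)$-RUD;
\item $X$ and $X^*$ are hereditarily indecomposable.
\end{enumerate}
\end{theorem}

The value $\delta=0$ is excluded, since $1$-RUC and $1$-RUD sequences are unconditional \cite[Section 2]{LAT}. The averages and the coding below follow Schlumprecht \cite{Sc} and Gowers and Maurey \cite{GM}, in the form described in \cite{AT}, and the dual is treated as in \cite{F2}. Gowers \cite{Go} added changes of signs to such a norm in order to get an asymptotically unconditional basis. Here we add an average over signs on \emph{arbitrary} partitions into intervals. These averages can be iterated without bound. We control them by dominating the norm with seminorms which already satisfy the RUC inequality, the essential one being the $p$-variation.

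\subsection{Admissible seminorms}

Fix $\lambda=1+\delta$, where we may assume $\delta\le1$. For $x\in c_{00}$ and an interval $E\subset\N$, let $Ex$ be the restriction of $x$ to $E$, and let $x(E)$ be the sum of the coordinates of $Ex$. For a partition $\mc P=(E_k)$ of $\N$ into intervals, put $x^{\mc P}=\sum_k\vep_kE_kx$. A seminorm $N$ on $c_{00}$ is \emph{admissible} if
$$
N(Ex)\le N(x)\qquad\text{and}\qquad\big(\E\,N(x^{\mc P})^2\big)^{1/2}\le\lambda N(x)
$$
for all $x$, $E$ and $\mc P$. It is \emph{carried by} an interval $I$ if $N(x)=N(Ix)$ for all $x$.

If $N$ is admissible, so is $x\mapsto N(f\cdot x)$, where $f\cdot x$ is the pointwise product with a fixed sequence $f$. By Minkowski's inequality, if $N_1,\dots,N_n$ are admissible, so is $(\sum_iN_i^p)^{1/p}$ for $1\le p\le2$. Let
$$
v_p(x)=\sup\Big\{\Big(\sum_l|x(I_l)|^p\Big)^{1/p}:I_1<I_2<\cdots\text{ intervals}\Big\}.
$$
We need Bretagnolle's inequality for the $p$-variation of a Rademacher sum \cite{Br,PX1}, with a constant tending to $1$ as $p\to1$.

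\begin{lemma}\label{var}
There is $p_0\in(1,3/2]$ such that $v_p$ is admissible for all $1<p\le p_0$.
\end{lemma}

\begin{proof}
Clearly $v_p(Ex)\le v_p(x)$. Let $1<p\le3/2$, $0<\theta<1/128$ and $\eta=\theta^6$. Suppose that $v_p(x)=1$, and put $a_k=x(E_k)$, so that $\sum_k|a_k|^p\le1$. For an interval $J$ of indices let $S(J)=\sum_{k\in J}\vep_ka_k$. For $r\in\mathbb Z$ let $S_r(J)$ be the part of this sum with $|a_k|\le\eta2^r$, and let $\nu_r$ be the largest number of disjoint intervals $J$ with $|S_r(J)|>\theta2^r$.

Stop the walk $S_r$ each time it has moved by more than $\theta2^{r-1}$ since the previous stop. Every interval counted by $\nu_r$ contains a stop, so orthogonality of the stopped increments gives
$$
\E\,\nu_r\le4\theta^{-2}4^{-r}\sum_{|a_k|\le\eta2^r}a_k^2.
$$
Summing a geometric series, we see that $R=\sum_r2^{(r+1)p}\nu_r$ satisfies
$$
\E R\le64\,\theta^{-2}\eta^{2-p}\sum_k|a_k|^p\le64\,\theta.
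$$
If $2^r<|S(J)|\le2^{r+1}$ and $|S_r(J)|\le\theta2^r$, then $(1-\theta)|S(J)|\le(\eta2^r)^{1-p}\sum_{k\in J}|a_k|^p$. In that case $|S(J)|^p\le c\sum_{k\in J}|a_k|^p$, where $c=(2/\eta)^{p-1}/(1-\theta)$. Therefore, for any disjoint intervals $J_l$,
$$
\sum_l|S(J_l)|^p\le c\sum_l\sum_{k\in J_l}|a_k|^p+R.
$$

Given $I_1<I_2<\cdots$, split each $I_l$ into a middle part $\bigcup_{k\in J_l}E_k$ and at most two end pieces, each inside a single $E_k$. The end pieces and the sets $E_k$, $k\in\bigcup_lJ_l$, are pairwise disjoint intervals. Since $v_p(x)=1$, the random variable $\xi=v_p(x^{\mc P})$ satisfies $\xi^p\le3^{p-1}(c+R)$.

For $p$ close enough to $1$, depending only on $\theta$, we have $3^{p-1}c\le1+2\theta$. Then $\zeta=(\xi-1-2\theta)_+\le(2R)^{1/p}$, so $\|\zeta\|_{L_1}\le(128\theta)^{2/3}$. In particular $\|\xi\|_{L_1}\le3$, and the Khintchine--Kahane inequality bounds $\|\zeta\|_{L_4}\le\|\xi\|_{L_4}$ by an absolute constant. As $\|\zeta\|_{L_2}\le\|\zeta\|_{L_1}^{1/3}\|\zeta\|_{L_4}^{2/3}$, we get $\|\xi\|_{L_2}\le\lambda$ if $\theta$ was chosen small enough.
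\end{proof}

\subsection{The space}

Choose an integer $q_1\ge30$ with $q_1/(q_1-1)\le p_0$, and define
$$
m_1=q_1,\qquad n_j=m_j^{4q_j},\qquad q_{j+1}=n_j,\qquad m_{j+1}=n_j^4,\qquad\frac1{p_j}+\frac1{q_j}=1.
$$
Note that $m_j\ge\max\{q_j,j^2\}$, that $n_j^{1/q_j}=m_j^4$, and that $n_{j-1}^{1/q_j}\le2$ for $j\ge2$.

Let $\mc Q$ be the countable set of finite sequences $s=(f_i,I_i,j_i)_{i=1}^t$, where $I_1<\dots<I_t$ are nonempty finite intervals, $f_i$ is a rational vector supported on $I_i$, and $j_i\in\N$. Fix an injection $\sigma:\mc Q\to4\N$ with $\sigma(s)>j_t+\max I_t$.

Consider the complete lattice of norms $\|\cdot\|$ on $c_{00}$ with $\|x\|_{\ell_\infty}\le\|x\|\le\|x\|_{\ell_1}$ and $\|Ex\|\le\|x\|$ for all intervals $E$. For such a norm put
$$
\|x\|_{(t)}=\sup\Big\{\sum_{l=1}^t\|E_lx\|:E_1<\dots<E_t\text{ intervals}\Big\},
$$
and, for even $j$, put $\|x\|_j=m_j^{-1}\|x\|_{(n_j)}$. For odd $j$, call $(f_i,I_i,j_i)_{i=1}^{n_j}\in\mc Q$ \emph{$j$-special} if
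$$
j_1=4j+2,\qquad j_{i+1}=\sigma\big((f_h,I_h,j_h)_{h\le i}\big),\qquad|f_i(x)|\le\|x\|_{j_i}\ \text{ for all }x.
$$
Let $\|x\|_j$ be the supremum of $m_j^{-1}|\sum_if_i(Ex)|$ over all $j$-special sequences and all intervals $E$. The right side of
\begin{equation}\label{norm}
\|x\|=\max\Big\{\|x\|_{\ell_\infty},\ \sup_j\|x\|_j,\ \lambda^{-1}\sup_{\mc P}\big(\E\|x^{\mc P}\|^2\big)^{1/2}\Big\}
\end{equation}
defines an order preserving map of the lattice into itself. By the Knaster--Tarski theorem, some norm satisfies \eqref{norm}. Let $X$ be the completion of $c_{00}$ under this norm. The unit vectors $(e_n)$ form a bimonotone basis, the norm is admissible, and
\begin{equation}\label{weight}
\|x\|_j\le m_j^{-1}\|x\|_{(n_j)}\qquad\text{for every }j.
\end{equation}

The next lemma will be used twice, in the following setting. We are given $j\ge2$, adjacent finite intervals $I_1<\dots<I_{n_j}$ with union $I$, integers $j<k_1<\dots<k_{n_j}$, and admissible seminorms $\rho_i$ carried by $I_i$, such that
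\begin{equation}\label{ris}
\max I_i\le k_{i+1}\quad(i<n_j),\qquad\|I_iy\|_{(n_{k_i})}\le\rho_i(y)\quad\text{for all }y.
\end{equation}
Put $B=(\sum_i\rho_i^{p_j})^{1/p_j}$, which is admissible. We say that a seminorm $\Psi$ \emph{splits} if
$$
\sum_{l=1}^t\Psi(E_ly)\le2\Psi(y)
$$
whenever $t\le n_{j-1}$ and $E_1<\dots<E_t$ are intervals, each a union of some of the $I_i$. By H\"older's inequality and $n_{j-1}^{1/q_j}\le2$, the seminorms $B$ and $y\mapsto v_{p_j}(f\cdot y)$ split. So does every sum $\sum_i\tau_i$ of seminorms $\tau_i$ carried by $I_i$.

\begin{lemma}\label{basic}
In this setting the following hold for all $y$ supported on $I$.
\begin{enumerate}
\item[(a)] $\|y\|_k\le2B(y)$ for every $k>j$.
\item[(b)] Suppose that $\Psi$ is admissible, splits, and dominates $\|\cdot\|_j$ on the vectors supported on $I$. Let $\Phi=\Psi+2B$. Then $\|y\|\le\Phi(y)$ and $\|y\|_{(n_{j-1})}\le4\Phi(y)$.
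\end{enumerate}
\end{lemma}

\begin{proof}
(a): If $k\le k_i$, then $\|I_iy\|_k\le\rho_i(y)/m_k$ by \eqref{weight}. If $i<n_j$ and $k\ge k_{i+1}$, then
$$
\|I_iy\|_k\le\frac{\|I_iy\|_{\ell_1}}{m_k}\le\frac{k\,\rho_i(y)}{m_k}\le\frac{\rho_i(y)}{\sqrt{m_k}}.
$$
Since $\sqrt{m_k}\ge n_j$, all these terms add up to at most $B(y)$. At most one index $i$ remains, and for it $\|I_iy\|_k\le\|I_iy\|\le B(y)$.

(b): Let $c\ge0$ be the least number such that $\|y\|\le\Phi(y)+c\|y\|_{\ell_1}$ for all $y$ supported on $I$. Given intervals $E_1<\dots<E_t$ with $t\le n_{j-1}$, let $E'_l$ be the union of the $I_i$ contained in $E_l$. At most $2t$ other intervals $I_i$ meet $\bigcup_lE_l$, and each contributes at most $\rho_i(y)$ to $\sum_l\|E_ly\|$. Their total contribution is at most $(2t)^{1/q_j}B(y)\le4B(y)$. As $\Phi$ splits, $\sum_l\|E'_ly\|\le2\Phi(y)+c\|y\|_{\ell_1}$. Thus
\begin{equation}\label{split}
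\|y\|_{(n_{j-1})}\le4\Phi(y)+c\|y\|_{\ell_1}.
\end{equation}

We now check that every term on the right of \eqref{norm} is at most $\Phi(y)+\lambda^{-1}c\|y\|_{\ell_1}$. For $\|y\|_k$ with $k<j$ this follows from \eqref{weight} and \eqref{split}. For $k=j$ it is the hypothesis, and for $k>j$ it is (a). Also $\|y\|_{\ell_\infty}\le B(y)$. For the last term, use that $\Phi$ is admissible and that $\|y^{\mc P}\|_{\ell_1}=\|y\|_{\ell_1}$. It follows that $c\le c/\lambda$, so $c=0$.
\end{proof}

By a \emph{rational block subspace} of $X$ or $X^*$ we mean the linear span of an infinite block sequence of $(e_n)$ or $(e_n^*)$ with rational coordinates.

\begin{lemma}\label{pair}
Let $V$ be a rational block subspace of $X$ (respectively, $X^*$), let $j$ be even, and let $a\in\N$. There are a finite interval $I$ with $\min I=a$, a vector $u$ and a rational functional $f$ supported on $I$, with $u\in V$ (respectively, $f\in V$), and admissible seminorms $\rho,\tau$ carried by $I$, such that for all $y$:
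\begin{enumerate}
\item[(i)] $f(u)=1$ and $|f(y)|\le\|y\|_j$;
\item[(ii)] $\|Iy\|_{(n_{j-1})}\le\rho(y)$, and $\rho(u)\le16$;
\item[(iii)] $\|Iy\|_k\le\tau(y)$ for all $k>j$, and $\tau(u)\le1/m_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that for every $M\ge2$ there are, arbitrarily far out, successive vectors $y_1,\dots,y_M$ and a finitely supported rational functional $g$ such that $x=M^{-1}\sum_ly_l$ satisfies
\begin{equation}\label{aver}
\|y_l\|\le2,\qquad\|g\|\le1,\qquad g(x)=1,\qquad x\in V\ \ (\text{respectively, }g\in V).
\end{equation}
As $q_k\to\infty$, there are an even $k$ and an integer $s$ with $2^s>m_k$ and $M^s\le n_k$.

Suppose that $V\subset X$. A sum of $M^s$ successive unit vectors has norm at least $M^s/m_k>(M/2)^s$. Grouping its terms $M$ at a time, repeatedly, we find successive $y_l\in V$ with $\|\sum_ly_l\|>(M/2)\max_l\|y_l\|$. Take $g$ almost norming their sum, and rescale the $y_l$.

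Suppose that $V\subset X^*$. A sum of $M^s$ successive norm one functionals has norm at most $m_k<2^s$. In the same way we find successive $g_l\in V$ with $\|\sum_lg_l\|<2\min_l\|g_l\|$. We may take them rational, with $\|\sum_lg_l\|\le1$ and $\|g_l\|\ge1/2$. Put $g=\sum_lg_l$, and choose $y_l$ supported in the range of $g_l$ with $\|y_l\|\le2$ and $g_l(y_l)=1$. This proves \eqref{aver}.

Now let $M=16t^2$, and let $J_1<\dots<J_M$ be adjacent intervals with union $J$ such that $y_l$ is supported on $J_l$. An interval cuts at most two of the $J_l$, so
$$
\|Jy\|_{(t)}\le\sum_l\|J_ly\|+2t\Big(\sum_l\|J_ly\|^2\Big)^{1/2}\qquad\text{for all }y.
$$
The right side is an admissible seminorm carried by $J$, and its value at $x$ is at most $3$.

Use this successively with $t=n_{k_i}$, where $k_1=j+1$ and $k_{i+1}=k_i+\max I_i$. We obtain adjacent intervals $I_1<\dots<I_{n_j}$ starting at $a$, pairs $(x_i,g_i)$ as in \eqref{aver} supported on $I_i$, and seminorms $\rho_i$ as in \eqref{ris} with $\rho_i(x_i)\le3$. Put
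$$
u=\frac{m_j}{n_j}\sum_ix_i,\qquad f=\frac1{m_j}\sum_ig_i.
$$
Then (i) holds. By \eqref{weight}, Lemma \ref{basic} applies with $\Psi=m_j^{-1}\sum_i\rho_i$. We have $\Psi(u)\le3$ and $B(u)\le3m_jn_j^{-1/q_j}=3m_j^{-3}$. Thus $\rho=4\Phi$ and $\tau=2B$ satisfy (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{HI}]
Assertion (1) follows from the admissibility of the norm. For (2), let $f\neq0$ be a finitely supported functional, and choose $x\in c_{00}$ with $\|x\|=1$ and $f(x)=\|f\|$. Since $f^{\mc P}(x^{\mc P})=\|f\|$ for every choice of signs, Jensen's inequality gives
$$
\E\|f^{\mc P}\|\ge\|f\|\,\E\frac1{\|x^{\mc P}\|}\ge\frac{\|f\|}{\lambda}.
$$

The basis is boundedly complete, because for even $j$ a sum of $n_j$ successive vectors of norm at least $1$ has norm at least $n_j/m_j$. If it were not shrinking, there would be $x^*\in B_{X^*}$ and a normalized block sequence $(y_l)$ with $x^*(y_l)\ge c>0$. Build the vector $u$ of Lemma \ref{pair} from averages of these $y_l$. The estimate (ii) did not involve the functionals, so $cm_j\le\|u\|\le16$ for every even $j$, which is impossible. Hence $X$ is reflexive.

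To prove (3), let $V_0,V_1$ be rational block subspaces, both of $X$ or both of $X^*$. Fix an odd $j\ge3$, and write $n=n_j$, $p=p_j$ and $q=q_j$. Apply Lemma \ref{pair} $n$ times, using $V_{i\bmod2}$ at the $i$-th step. This gives a $j$-special sequence $(f_i,I_i,j_i)_{i=1}^n$ with adjacent intervals, together with vectors $u_i$ and seminorms $\rho_i,\tau_i$ satisfying (i)--(iii) for the index $j_i$. By the growth of $\sigma$, \eqref{ris} holds with $k_i=j_i-1$. Let $I$ and $B$ be as in Lemma \ref{basic}, and put
$$
F=\sum_if_i,\qquad u=\sum_i(-1)^iu_i.
$$
We will show that
\begin{equation}\label{goal}
\|u\|\le100\,n^{1/p}=100\,n/m_j^4.
\end{equation}

\emph{A seminorm dominating $\|\cdot\|_j$.} Let $y$ be supported on $I$, let $E$ be an interval, and let $(f'_l,I'_l,j'_l)_{l=1}^n$ be any $j$-special sequence. Let $d$ be the first index at which it differs from ours, with $d=n+1$ if there is none. Then
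$$
\Big|\sum_{l<d}f'_l(Ey)\Big|\le v_p(F\cdot y).
$$
Since $\sigma$ is injective and $4j+2$ is not in its range, $j'_l\ne j_i$ whenever $l\ge d$ and $(l,i)\ne(d,d)$. For these pairs,
$$
|f'_l(EI_iy)|\le\|I_iy\|_{j'_l}\le\frac{\rho_i(y)}{m_{j+1}}+\tau_i(y),
$$
by (ii) if $j'_l<j_i$ and by (iii) if $j'_l>j_i$. The pair $(d,d)$ contributes at most $\rho_d(y)\le B(y)$. As $m_{j+1}\ge n^2$, we conclude that $\|y\|_j\le\Psi(y)$, where
$$
\Psi(y)=\frac1{m_j}\Big(v_p(F\cdot y)+2B(y)+n\sum_i\tau_i(y)\Big).
$$
This seminorm splits, and it is admissible by Lemma \ref{var}. Thus Lemma \ref{basic} gives $\|u\|\le\Psi(u)+2B(u)$. Here $B(u)\le16n^{1/p}$ and $n\sum_i\tau_i(u)\le n^2/m_{j+1}\le1$.

\emph{The $p$-variation of $F\cdot u$.} We claim that $\|u_i\|_{(t)}\le16\,t^{1/(2q)}$ for every $t$. For $t\le n_{j+1}$ this follows from (ii), since $j_i-1\ge j+1$. Otherwise take $s\ge2$ with $n_{j+1}^{s-1}<t\le n_{j+1}^s$. As $j+1$ is even, we may iterate the inequality $\|x\|_{(n_{j+1})}\le m_{j+1}\|x\|$ to get
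$$
\|u_i\|_{(t)}\le16\,m_{j+1}^s\le16\,m_{j+1}^{2(s-1)}\le16\,t^{1/(2q_{j+1})},
$$
which proves the claim.

Put $w_i=f_i\cdot u_i$, so that $|w_i(J)|\le\|Ju_i\|$ for every interval $J$. By the claim, for disjoint intervals $J_l$ the $t$-th largest of the numbers $|w_i(J_l)|$ is at most $16\,t^{1/(2q)-1}$. Hence
$$
v_p(w_i)\le16\Big(\sum_{t\ge1}t^{-(p+1)/2}\Big)^{1/p}\le32q.
$$
Now $F\cdot u=\sum_i(-1)^iw_i$ and $w_i(I_i)=1$. Split each member of a family of disjoint subintervals of $I$ into a union of whole intervals $I_i$ and at most two end pieces. At most $n$ of the middle parts are nonempty, and on each of them $F\cdot u$ has sum $0$ or $\pm1$. By Minkowski's inequality,
$$
v_p(F\cdot u)\le n^{1/p}+2\Big(\sum_iv_p(w_i)^p\Big)^{1/p}\le65\,q\,n^{1/p}.
$$
As $m_j\ge q\ge30$, we obtain $\Psi(u)\le67n^{1/p}$, and \eqref{goal} follows.

\emph{Conclusion.} We have $\|F\|\le m_j$ by \eqref{norm}, and $F(\sum_iu_i)=n=\sum_i(-1)^if_i(u)$. Together with \eqref{goal}, this gives
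$$
\Big\|\sum_i(-1)^iu_i\Big\|\le\frac{100}{m_j^3}\Big\|\sum_iu_i\Big\|,\qquad
\Big\|\sum_if_i\Big\|\le\frac{100}{m_j^3}\Big\|\sum_i(-1)^if_i\Big\|.
$$
Since $j$ is arbitrarily large, the unit spheres of $V_0$ and $V_1$ are at distance zero. Every infinite dimensional closed subspace of $X$ or $X^*$ contains an arbitrarily small perturbation of a rational block subspace. So the same holds for any two such subspaces of $X$, or of $X^*$, and this is (3).
\end{proof}

The space just constructed contains $\ell_1^n$'s uniformly, by \eqref{norm} and the usual blocking argument. We do not know whether the conclusion of Theorem \ref{HI} is compatible with the one-sided martingale inequalities.

\begin{problem}
Does every infinite dimensional UMD$^+$ space, or every infinite dimensional UMD$^-$ space, contain an unconditional basic sequence?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Al} D. J. Aldous, \emph{Unconditional bases and martingales in $L_p(F)$}, Math. Proc. Cambridge Philos. Soc. 85 (1979), 117--123.

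\bibitem{AT} S. A. Argyros and A. Tolias, \emph{Methods in the theory of hereditarily indecomposable Banach spaces}, Mem. Amer. Math. Soc. 170 (2004).

\bibitem{BKPS} P. Billard, S. Kwapie\'n, A. Pe\l czy\'nski and Ch. Samuel, \emph{Biorthogonal systems of random unconditional convergence in Banach spaces}, Texas Functional Analysis Seminar 1985--1986, Longhorn Notes, 13--35.

\bibitem{Br} J. Bretagnolle, \emph{$p$-variation de fonctions al\'eatoires}, S\'eminaire de Probabilit\'es VI, Lecture Notes in Math. 258, Springer, 1972.

\bibitem{Bu} D. L. Burkholder, \emph{Martingales and Fourier analysis in Banach spaces}, Probability and Analysis (Varenna, 1985), Lecture Notes in Math. 1206, Springer, 1986, 61--108.

\bibitem{F1} V. Ferenczi, \emph{A uniformly convex hereditarily indecomposable Banach space}, Israel J. Math. 102 (1997), 199--225.

\bibitem{F2} V. Ferenczi, \emph{Quotient hereditarily indecomposable Banach spaces}, Canad. J. Math. 51 (1999), 566--584.

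\bibitem{Ga} D. J. H. Garling, \emph{Random martingale transform inequalities}, Probability in Banach Spaces 6, Birkh\"auser, 1990, 101--119.

\bibitem{Go} W. T. Gowers, \emph{A hereditarily indecomposable space with an asymptotic unconditional basis}, Geometric Aspects of Functional Analysis (Israel, 1992--1994), Birkh\"auser, 1995.

\bibitem{GM} W. T. Gowers and B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach Spaces, Vol. I}, Springer, 2016.

\bibitem{Ja} R. C. James, \emph{Super-reflexive spaces with bases}, Pacific J. Math. 41 (1972), 409--419.

\bibitem{Jo} W. B. Johnson, \emph{On quotients of $L_p$ which are quotients of $\ell_p$}, Compositio Math. 34 (1977), 69--89.

\bibitem{JMS} W. B. Johnson, B. Maurey and G. Schechtman, \emph{Weakly null sequences in $L_1$}, J. Amer. Math. Soc. 20 (2007), 25--36.

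\bibitem{JZh} W. B. Johnson and B. Zheng, \emph{A characterization of subspaces and quotients of reflexive Banach spaces with unconditional bases}, Duke Math. J. 141 (2008), 505--518.

\bibitem{JZi} W. B. Johnson and M. Zippin, \emph{Subspaces and quotient spaces of $(\sum G_n)_{\ell_p}$ and $(\sum G_n)_{c_0}$}, Israel J. Math. 17 (1974), 50--55.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces I}, Springer, 1977.

\bibitem{LAT} J. Lopez-Abad and P. Tradacete, \emph{Bases of random unconditional convergence in Banach spaces}, arXiv:1408.0478.

\bibitem{OS} E. Odell and Th. Schlumprecht, \emph{A universal reflexive space for the class of uniformly convex Banach spaces}, Math. Ann. 335 (2006), 901--916.

\bibitem{Pe} A. Pe\l czy\'nski, \emph{Any separable Banach space with the bounded approximation property is a complemented subspace of a Banach space with a basis}, Studia Math. 40 (1971), 239--243.

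\bibitem{Pi1} G. Pisier, \emph{Some results on Banach spaces without local unconditional structure}, Compositio Math. 37 (1978), 3--19.

\bibitem{Pi2} G. Pisier, \emph{Martingales in Banach Spaces}, Cambridge University Press, 2016.

\bibitem{PX1} G. Pisier and Q. Xu, \emph{The strong $p$-variation of martingales and orthogonal series}, Probab. Theory Related Fields 77 (1988), 497--514.

\bibitem{PX2} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1459--1517.

\bibitem{Sc} Th. Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. 76 (1991), 81--95.

\bibitem{Zi} M. Zippin, \emph{Banach spaces with separable duals}, Trans. Amer. Math. Soc. 310 (1988), 371--379.

\end{thebibliography}
\end{document}
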